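\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\calX}{\mathcal X}
\newcommand{\Sat}{A_g^{\operatorname{Sat}}}
\newcommand{\Perf}{A_g^{\operatorname{Perf}}}
\newcommand{\Est}{E_{\operatorname{st}}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Div}{div}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[Smooth models of $A_g$]{No smooth birational model of the moduli space of abelian varieties has stable cohomology}
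\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for large $g$ every smooth projective variety birational to the moduli space $A_g$ of principally polarized abelian varieties has Picard number at least $(g/29)^{g^2/4}$, although the canonical model of $A_g$ has Picard number two. The same bound holds for the Hodge number $h^{12,1}$. Thus the cohomology of smooth models of $A_g$ cannot stabilize, and is not algebraic in bounded degree, however the models are chosen. The reason is that most unimodular lattices of rank at most $g$ define divisors that lie on all smooth models. We also show that the stringy $E$-function of the canonical model stabilizes up to a finite codegree and no further. This threshold is a sphere packing constant between $19.5$ and $4\pi e$.
\end{abstract}

\maketitle

\section*{Introduction}

All varieties in this paper are complex. Let $A_g$ be the coarse moduli space of principally polarized abelian varieties of dimension $g$, and put $d:=\dim A_g=g(g+1)/2$. By a theorem of Borel \cite{borel}, in degrees $k<g$ the rational cohomology of $A_g$ agrees with the polynomial ring
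$$
R:=\QQ[\lambda_1,\lambda_3,\lambda_5,\dots]
$$
in the odd Chern classes of the Hodge bundle $\EE$.

It is natural to look for complete models of $A_g$ with similar behavior. Charney and Lee \cite{chle} established stability for the Satake compactification $\Sat$. Grushevsky, Hulek and Tommasi \cite{ght1} showed that the homology of the perfect cone compactification $\Perf$ is stable and algebraic in codegree less than $g$. In \cite{ght2} they extended this to all small admissible collections of fans, and gave an algorithm for the stable Betti numbers in the additive case. If the spaces are also rationally smooth, as the matroidal partial compactification is, the stable cohomology is a polynomial Hopf algebra. However, each of these examples is either singular or non-compact. For smooth toroidal compactifications, Canning, Petersen and Ta\"ibi \cite{cpt} showed that only a short list of Hodge structures can occur in degree at most $23$.

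This leaves open whether some smooth projective model of $A_g$ has stable cohomology. By a \emph{smooth model} we mean any smooth projective variety birational to $A_g$. It need not contain $A_g$, and it need not map to any of the usual compactifications. One might expect small smooth models to exist, since Shepherd-Barron \cite{sb} proved that for $g\ge12$ the canonical model of $A_g$ is $\Perf$, whose Picard number is two. Our main result says that there are none.

\begin{thm}\label{thm:main}
For all sufficiently large $g$, every smooth model $X$ of $A_g$ satisfies
$$
\rho(X)\ge (g/29)^{g^2/4}\qquad\text{and}\qquad h^{12,1}(X)\ge (g/29)^{g^2/4},
$$
where $\rho$ is the Picard number. Consequently $b_k(X)\ge(g/29)^{g^2/4}$ for all even $k$ with $2\le k\le 2d-2$ and all odd $k$ with $13\le k\le 2d-13$.
\end{thm}

So both conclusions of \cite{ght1,ght2}, stability and algebraicity in bounded degree, fail for every sequence of smooth models.

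We prove this by finding divisors that no smooth model can omit. A \emph{lattice} is a positive definite integral symmetric bilinear form $T$, considered up to isometry. A non-zero lattice is \emph{additively indecomposable} if its Gram matrix is not the sum of two non-zero positive semidefinite integral matrices. The \emph{dyadic trace} of a lattice of rank $r$ is
\begin{equation}\label{eq:w}
w(T):=\inf\{\tr(QT)\ :\ Q\text{ real positive definite},\ \min Q\ge1\},
\end{equation}
where $\min Q$ is the minimum of $Q$ on $\ZZ^r\setminus\{0\}$. An additively indecomposable lattice $T$ of rank at most $g$ spans a rational ray in the cone of semidefinite forms, and thus defines a toroidal boundary divisor $E_T$.

\begin{thm}\label{thm:essential}
Let $g\ge13$, and let $T$ be an additively indecomposable lattice of rank at most $g$ with $w(T)<(g-1)/6$. Then $E_T$ is a divisor on every smooth model of $A_g$.
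\end{thm}

The number $w(T)$ is the log discrepancy of $E_T$ over $\Perf$. Theorem~\ref{thm:main} rests on the observation that this number stays \emph{bounded} on most unimodular lattices as the rank grows, because these lattices are good sphere packings.

For resolutions of a toric singularity, the analogue of Theorem~\ref{thm:essential} is the description of essential divisors by Bouvier and Gonzalez-Sprinberg \cite{bgs} and by Ishii and Koll\'ar \cite{ik}. There one starts with a morphism to the singular variety. We have no such morphism. Moreover $E_T$ is uniruled when $T$ has rank at least two, so its own geometry does not prevent it from being contracted. The main step is to show that the rational map from an arbitrary smooth model to $\Sat$ is regular at the generic point of the centre of $E_T$. We bound its order of indeterminacy using Shepherd-Barron's nef divisor, and then show that this order is a half-integer, and so must vanish. After that we deform an arc and compare monodromies, in the spirit of the topological approach to the Nash problem \cite{fp}.

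\smallskip
Since the cohomology of smooth models is unstable, one may try instead to weight their strata by discrepancies. This gives Batyrev's stringy $E$-function $\Est(\Perf;u,v)$, a birational invariant of $A_g$. We expand it in descending powers of $q:=uv$, and call $2d-a-b$ the \emph{codegree} of $u^av^b$. Define
$$
\kappa:=\sup\{B\ :\ \text{only finitely many lattices, of all ranks, satisfy } w(T)\le B\},
$$
and let $\gamma_r$ be the Hermite constant.

\begin{thm}\label{thm:stringy}
One has
$$
9.79<\liminf_{r\to\infty}\frac r{\gamma_r}\le\kappa\le2\pi e,
$$
and $2\kappa$ is the threshold for the stability of $\Est(\Perf)$, in the following sense.
\begin{itemize}
\item[(i)] If $B<\kappa$, then for large $g$ the terms of $\Est(\Perf)$ of codegree at most $2B$ are those of
$$
q^d\prod_{i\ge1\text{ odd}}\frac1{1-q^{-i}}\ \sum_{w(T)\le B}q^{-w(T)},
$$
where the sum is over lattices, including the zero lattice.
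\item[(ii)] If $\kappa<B<\kappa+1$, then the sum of the coefficients of the monomials $q^{d-a}$ with $a\le B$ in $\Est(\Perf)$ tends to infinity with $g$.
\end{itemize}
\end{thm}

We do not determine $\kappa$. By the inequalities above, if stability fails in some codegree below $4\pi e$, then in infinitely many dimensions there are lattice packings exponentially denser than the Minkowski--Hlawka bound.

\subsection*{The structure of the paper}
Section~\ref{sec:lattices} collects the facts we need about $\Perf$ and constructs many lattices of bounded dyadic trace. In Section~\ref{sec:monodromy} we estimate the discrepancy of an arbitrary divisor in terms of its local monodromy. Theorem~\ref{thm:essential} is proved in Section~\ref{sec:essential}, Theorem~\ref{thm:main} in Section~\ref{sec:main}, and Theorem~\ref{thm:stringy} in Section~\ref{sec:stringy}. Section~\ref{sec:examples} gives numerical examples, and shows that rationally smooth toroidal compactifications are unstable as well.

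\section{Perfect cones and lattices of bounded dyadic trace}\label{sec:lattices}

From now on $g\ge13$, and we abbreviate $Y:=\Perf$. Our references for toroidal compactifications are \cite{amrt,fc}. Lattices of rank at most $g$ correspond to $\GL(g,\ZZ)$-orbits of positive semidefinite integral $g\times g$ matrices, by dividing out the kernel.

Let $L$ be the $\QQ$-line bundle of modular forms of weight one. It is ample on $\Sat$, and we use the same letter for its pullbacks. Let $D\subset Y$ be the reduced boundary divisor. We will use the following known results.

\begin{thm}\label{thm:known}
\begin{itemize}
\item[(i)] \textup{(Shepherd-Barron \cite{sb})} The variety $Y$ is projective and $\QQ$-factorial, $K_Y+D=(g+1)L$, and $12L-D$ is nef.
\item[(ii)] \textup{(Barnes--Cohn \cite{bc})} Every non-zero lattice satisfies $w(T)\ge1$.
\end{itemize}
\end{thm}

The identification in (i) is the determinant of the Kodaira--Spencer isomorphism $\Sym^2\EE\cong\Omega^1$. By the definition of the perfect cone decomposition, $w$ is linear on each perfect cone and equals $1$ on the primitive rank one forms that generate the cone. In other words, $w$ is the piecewise linear function that defines the $\QQ$-Cartier divisor $D$.

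The name dyadic trace is due to Poor and Yuen \cite{py}. For a lattice of rank $r\ge1$ one has the familiar bounds
\begin{equation}\label{eq:bounds}
\frac r{\gamma_r}(\det T)^{1/r}\le w(T)\le\frac r{\min(T^{-1})}.
\end{equation}
The first follows from $\tr(QT)\ge r(\det Q\det T)^{1/r}$ and $\min Q\le\gamma_r(\det Q)^{1/r}$. For the second, take $Q$ proportional to $T^{-1}$ in \eqref{eq:w}.

The next lemma goes back to Erd\H os and Ko \cite{ek}.

\begin{lm}\label{lm:ek}
A non-zero unimodular lattice that is not an orthogonal sum of two non-zero lattices is additively indecomposable.
\end{lm}

\begin{proof}
Suppose $T=T_1+T_2$, and let $\Lambda,\Lambda_1,\Lambda_2$ be the lattices defined by these three forms. The diagonal map embeds $\Lambda$ isometrically in $\Lambda_1\perp\Lambda_2$. Being unimodular, $\Lambda$ is an orthogonal summand. By Eichler's theorem \cite[Ch.~II, \S6]{mh}, the indecomposable orthogonal summands of a positive definite lattice are uniquely determined as sublattices. Hence $\Lambda$ lies in $\Lambda_1$ or in $\Lambda_2$, which means that $T_2=0$ or $T_1=0$.
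\end{proof}

\begin{prop}\label{prop:many}
Fix $\varepsilon>0$, and let $\mathcal U_r$ be the set of unimodular lattices $T$ of rank $r$ with $\Aut(T)=\{\pm1\}$ and $w(T)\le2\pi e+\varepsilon$. All these lattices are additively indecomposable, and as $r\to\infty$,
$$
\log\#\,\mathcal U_r\ge\frac{r^2}4\log\frac r{2\pi e^{3/2}}-O(r\log r).
$$
\end{prop}

\begin{proof}
The first claim follows from Lemma~\ref{lm:ek}, since an orthogonal sum has at least four automorphisms.

The odd unimodular lattices of rank $r$ form one genus. Give each of them the weight $1/\#\Aut(T)$. By the Minkowski--Siegel formula, the total weight $m_r$ satisfies
$$
\log m_r=\frac{r^2}4\log\frac r{2\pi e^{3/2}}+O(r\log r).
$$
By Siegel's formula, the weighted average number of non-zero vectors of norm at most $k$ is $O(\omega_r(k+1)^{r/2})$, where $\omega_r$ is the volume of the unit ball. Both facts are in \cite[Ch.~II, \S9]{mh}, the second in the proof of the Conway--Thompson theorem. For $k=r/(2\pi e+\varepsilon)$ this average tends to zero. So the lattices with $\min T\le k$ have total weight $o(m_r)$. By Bannai's theorem \cite{bannai}, the lattices with $\Aut(T)\ne\{\pm1\}$ also have total weight $o(m_r)$.

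Each remaining lattice has weight $1/2$, so there are $(2-o(1))m_r$ of them. They lie in $\mathcal U_r$ by \eqref{eq:bounds}, because $T^{-1}$ is isometric to $T$.
\end{proof}

\section{Local monodromy and discrepancies}\label{sec:monodromy}

A \emph{divisor over $Y$} is a prime divisor $E$ on some smooth model $W$, identified with its valuation $v_E$ on the function field of $A_g$. We may always assume that $W$ dominates $Y$. We write $a_Y(E)$ for the log discrepancy, that is, one plus the coefficient of $E$ in $K_{W/Y}$. We also put
$$
\alpha(E):=a_Y(E)-v_E(D),
$$
which is the log discrepancy for the pair $(Y,D)$.

Let $A_g^\circ\subset A_g$ be the locus where the automorphism group is $\{\pm1\}$. Its preimage in Siegel space is a covering space with group $\Sp(2g,\ZZ)/\pm1$. Choose a small polydisc $P\subset W$ around a general point of $E$, with coordinates $(s,x_2,\dots,x_d)$ in which $E=\{s=0\}$. Then $P^*:=P\setminus E$ is an open subset of $A_g^\circ$. A positive loop around $E$ has a monodromy $\pm M$ with $M\in\Sp(2g,\ZZ)$, well defined up to conjugacy. Each choice of the sign gives a family of abelian varieties over $P^*$, so $M$ is quasi-unipotent.

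\begin{df}
The divisor $E$ is \emph{unipotent} if one of $\pm M$ is unipotent. We then write this element as $1+N$, where $N^2=0$. With the usual sign convention for the symplectic form $\omega$, the form $b_E(x,y):=\omega(x,Ny)$ on $\ZZ^{2g}$ is symmetric, integral and positive semidefinite. We denote the lattice it defines by $T_E$.
\end{df}

For unipotent $E$, the period matrix on $P^*$ has the form
\begin{equation}\label{eq:period}
\tau=\frac{\log s}{2\pi i}\begin{pmatrix}T_E&0\\0&0\end{pmatrix}+(\text{holomorphic on }P)
\end{equation}
in a suitable symplectic basis.

We will show that divisors of small discrepancy are unipotent. This requires an eigenvalue estimate of the kind introduced by Tai \cite{tai}. Let $\|a\|$ denote the distance from $a$ to the nearest integer.

\begin{lm}\label{lm:age}
Let $\mu_j=e^{2\pi ia_j}$, $1\le j\le g$, be roots of unity such that $\prod_j(x-\mu_j)(x-\bar\mu_j)\in\ZZ[x]$. Unless all $\mu_j$ equal $1$ or all equal $-1$, one has
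$$
\sum_{i\le j}\|a_i+a_j\|\ge\frac{g-1}6.
$$
\end{lm}

\begin{proof}
Suppose first that $\|a_i-a_k\|\ge1/6$ for some $i,k$. For each $j\ne k$ we have $\|a_i+a_j\|+\|a_k+a_j\|\ge1/6$. The $2(g-1)$ unordered pairs occurring here are distinct, so the claim follows.

Otherwise all the $a_j$ are at distance less than $1/6$ from each other in $\RR/\ZZ$. If some $\mu_j$ has order $m\ge3$, then by Galois invariance the numbers $\|a_j\|$ include every $k/m<1/2$ with $k\ge1$ prime to $m$. The largest and smallest of these fractions differ by at least $1/2-3/m\ge1/6$ if $m\ge9$, and by $1/5$, $2/7$, $1/4$ if $m=5,7,8$. Hence only the orders $1,2,3,4,6$ occur.

If some $a_j$ is $0$ or $1/2$, then all $a_j$ are equal to it, which is excluded. So up to a common sign all $a_j$ lie in $\{1/6,1/4,1/3\}$, and each of the $d$ terms of the sum is at least $1/3$.
\end{proof}

Fix a non-zero meromorphic modular form $\varphi$ of weight two, for instance a quotient of two Eisenstein series. Its divisor $\Div\varphi$ is a $\QQ$-divisor on $Y$ of class $2L$.

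\begin{prop}\label{prop:disc}
Let $E$ be a divisor over $Y$.
\begin{itemize}
\item[(i)] If $E$ is not unipotent, then $a_Y(E)\ge\alpha(E)\ge(g-1)/6$.
\item[(ii)] If $E$ is unipotent, then
$$
v_E(D)=w(T_E),\qquad a_Y(E)\ge\max\{1,w(T_E)\},\qquad v_E(\Div\varphi)\in\ZZ.
$$
\end{itemize}
In particular $a_Y(E)\ge1$ for every $E$.
\end{prop}

\begin{proof}
Choose the sign of $M$, and an integer $n\ge1$ such that $M^n$ is unipotent. On the cover $\widetilde P\to P$ given by $s=t^n$, the family has a semi-abelian extension. Its Hodge bundle $\EE$ is a vector bundle on $\widetilde P$ whose determinant is the pullback of $L$, and the Kodaira--Spencer map extends to
$$
\mathrm{KS}\colon\Sym^2\EE\longrightarrow\Omega^1_{\widetilde P}(\log\{t=0\});
$$
see \cite[III.9 and V.2]{fc}. Since $\det\mathrm{KS}$ is the map that identifies $(g+1)L$ with $K_Y+D$, it vanishes along $t=0$ to order exactly $n\,\alpha(E)$.

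Let $\zeta=e^{2\pi i/n}$. The deck transformation $t\mapsto\zeta t$ acts on $\EE$, and $\mathrm{KS}$ is equivariant. Choose a local frame $e_1,\dots,e_g$ of eigensections, with eigenvalues $\mu_j=e^{2\pi ia_j}$. The fibre of $\EE$ at $t=0$ is the subspace $F^1$ of the limit mixed Hodge structure, on which the deck transformation acts through the semisimple part of $M^{\pm1}$. Hence the $\mu_j$ and $\bar\mu_j$ together are the eigenvalues of $M$.

Write $\mu_i\mu_j=\zeta^{c_{ij}}$ with $0\le c_{ij}<n$. The coefficients of $\mathrm{KS}(e_ie_j)$ in the invariant frame $dt/t,dx_2,\dots,dx_d$ are holomorphic eigenfunctions with eigenvalue $\zeta^{c_{ij}}$. They are therefore divisible by $t^{c_{ij}}$. Taking the determinant gives
$$
\alpha(E)\ge\sum_{i\le j}\frac{c_{ij}}n\ge\sum_{i\le j}\|a_i+a_j\|.
$$
If neither $M$ nor $-M$ is unipotent, then Lemma~\ref{lm:age} applies and proves (i).

If $E$ is unipotent we take $n=1$. Then $\varphi$ is a meromorphic section of the line bundle $(\det\EE)^2$ on $P$ itself, so its order along $E$ is an integer. In a toric chart of $Y$, a multiple of $D$ is cut out by the character given by the same multiple of $w$. So \eqref{eq:period} gives $v_E(D)=w(T_E)$. As $\alpha(E)\ge0$, we get $a_Y(E)\ge w(T_E)$, and this is at least $1$ if $T_E\ne0$. If $T_E=0$, then $\mathrm{KS}$ takes values in holomorphic forms, so $\alpha(E)\ge1$.
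\end{proof}

We now define the divisors in Theorem~\ref{thm:essential}. Let $T$ be a lattice of rank $r$, with $1\le r\le g$, which is \emph{primitive}: it is not a proper multiple of an integral form. Additively indecomposable lattices are primitive. Take an admissible fan in which $T$ spans a ray, and let $E_T$ be the corresponding divisor on the coarse toroidal compactification. Its valuation does not depend on the fan. An open subset of $E_T$ is the quotient by $\Aut(T)$ of a torus bundle over the fibre power $\calX_{g-r}^{\times r}$ of the universal abelian variety; see \cite[\S2]{ght1}.

\begin{lm}\label{lm:ET}
The divisor $E_T$ is unipotent, its lattice is $T$, and $a_Y(E_T)=w(T)$. In particular, different lattices give different divisors.
\end{lm}

\begin{proof}
The form $\bigwedge d\tau_{ij}$ has a simple pole along each toroidal boundary divisor, so $\alpha(E_T)=0$. By Proposition~\ref{prop:disc}(i), $E_T$ is unipotent. A disc transverse to the boundary divisor in a toric chart has monodromy given by $T$. Its image in the coarse space meets $E_T$ with some multiplicity $m\ge1$, so $T=m\,T_{E_T}$. Since $T$ is primitive, $m=1$. Finally $a_Y(E_T)=v_{E_T}(D)=w(T)$.
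\end{proof}

\section{Divisors that lie on every smooth model}\label{sec:essential}

Let $X$ be a smooth model and $E$ a divisor over $Y$. Choose a smooth model $W$ that contains $E$ and has birational morphisms $p\colon W\to X$ and $p'\colon W\to Y$. For a $\QQ$-divisor $H$ on $Y$ put
$$
H_X:=p_*p'^*H=\sum_Fv_F(H)\,F,\qquad \delta_E(H):=v_E(H_X)-v_E(H).
$$
Here and below $F$ runs over the prime divisors of $X$. The number $\delta_E(H)$ is linear in $H$ and vanishes on principal divisors. If $H$ is nef, then $p^*H_X-p'^*H$ is effective by the negativity lemma \cite[Lemma~3.39]{km}, and so $\delta_E(H)\ge0$.

\begin{lm}\label{lm:formula}
The log discrepancies of $E$ over $Y$ and over $X$ are related by
\begin{multline}\label{eq:key}
a_Y(E)=a_X(E)+\sum_F\bigl(a_Y(F)-1\bigr)v_E(F)\\+(g-11)\,\delta_E(L)+\delta_E(12L-D).
\end{multline}
All terms on the right are non-negative, and $a_X(E)$ is at least the codimension of the centre of $E$ on $X$.
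\end{lm}

\begin{proof}
Represent all canonical divisors by the same rational $d$-form. Comparing both pullbacks with $K_W$ gives $a_Y(E)-a_X(E)=v_E(K_X)-v_E(K_Y)$. On the other hand,
$$
K_X=(K_Y)_X+\sum_F\bigl(a_Y(F)-1\bigr)F.
$$
Substituting this and $K_Y=(g-11)L+(12L-D)$ gives \eqref{eq:key}. The signs follow from Proposition~\ref{prop:disc} and Theorem~\ref{thm:known}(i). The last assertion holds because $X$ is smooth.
\end{proof}

\begin{prop}\label{prop:regular}
Assume that $a_Y(E)<(g-1)/6$, and let $Z\subset X$ be the centre of $E$. Then $E$ and all prime divisors $F\supset Z$ are unipotent, and the rational map $f\colon X\dashrightarrow\Sat$ is regular at the generic point of $Z$.
\end{prop}

\begin{proof}
Since $X$ is smooth, $v_E(F)$ is a positive integer if $F\supset Z$, and is zero otherwise. For $F\supset Z$, formula \eqref{eq:key} therefore gives $a_Y(F)\le a_Y(E)$. By Proposition~\ref{prop:disc}(i), both $E$ and $F$ are unipotent. Proposition~\ref{prop:disc}(ii) now shows that
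$$
2\,\delta_E(L)=\sum_{F\supset Z}v_F(\Div\varphi)\,v_E(F)-v_E(\Div\varphi)
$$
is an integer. On the other hand, \eqref{eq:key} and $g\ge13$ give
$$
0\le\delta_E(L)\le\frac{a_Y(E)-1}{g-11}<\frac{g-7}{6(g-11)}\le\frac12.
$$
Hence $\delta_E(L)=0$.

Take a very ample multiple $mL$ on $\Sat$, and a member of $|mL|$ that does not contain the centre of $E$. Let $H$ be its pullback to $Y$. Then $v_E(H)=0$, so $v_E(H_X)=m\,\delta_E(L)=0$. Thus $H_X$ is a member of the linear system defining $f$ that does not contain $Z$.
\end{proof}

\begin{prop}\label{prop:sum}
Under the same assumption, $b_E=b_1+\dots+b_n$, where each $b_j$ is $\Sp(2g,\ZZ)$-equivalent to $b_{F_j}$ for some prime divisor $F_j\supset Z$ of $X$.
\end{prop}

\begin{proof}
Let $X^\circ\subset X$ be a dense Zariski open set that $f$ identifies with an open subset of $A_g^\circ$, and let $\Delta:=X\setminus X^\circ$. Take a general point $e\in E$ and put $x:=p(e)\in Z$. By Proposition~\ref{prop:regular}, $f$ is holomorphic near $x$.

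Choose a point $y$ above $f(x)$ in the union of Siegel space and its rational boundary components. Let $\Gamma_y\subset\Sp(2g,\ZZ)$ be its stabilizer. This group contains $-1$, preserves a rational isotropic subspace $I$ (possibly zero), and acts on $I^\perp/I$ through a finite group. By the construction of $\Sat$ in \cite{bb}, a neighborhood of $f(x)$ is the quotient by $\Gamma_y$ of a neighborhood of $y$ in the Satake topology. Hence for a small ball $U\subset X$ around $x$, the monodromy of $U\setminus\Delta$ takes values in $\Gamma_y/\pm1$. We may also assume that every irreducible component of $\Delta$ meeting $U$ contains $Z$.

Consider a small closed disc in $W$ transverse to $E$ at $e$, and map it to $U$ by $p$. Its boundary loop lies in $U\setminus\Delta$ and has the monodromy $\pm(1+N)$ of $E$. Translate the disc by a small general vector. This does not change the homotopy class of the boundary loop. The new disc meets $\Delta$ transversally, and only at smooth points of its divisorial components. The disc is holomorphic, so all intersections are positive. The boundary loop is thus a product of positive meridians around prime divisors $F_1,\dots,F_n$, not necessarily distinct, all of which contain $Z$. These divisors are unipotent, so
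\begin{equation}\label{eq:product}
1+N=\pm(1+N_1)\cdots(1+N_n),
\end{equation}
where $1+N_j\in\Gamma_y$ and the form $b_j:=\omega(\cdot,N_j\,\cdot)$ is equivalent to $b_{F_j}$.

On $I^\perp/I$ the element $1+N_j$ is both unipotent and of finite order, so it is trivial there. Thus $N_jI^\perp\subset I$, and $b_j(z,z)=0$ for all $z\in I^\perp$. As $b_j$ is semidefinite, $I^\perp$ lies in its kernel. This means that $N_j$ kills $I^\perp$, and by the symmetry of $b_j$ its image lies in $I$. Hence $N_iN_j=0$ for all $i,j$. The product in \eqref{eq:product} is therefore the unipotent element $1+\sum N_j$, the sign is $+$, and $N=\sum N_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:essential}]
By Lemma~\ref{lm:ET}, Proposition~\ref{prop:sum} applies to $E=E_T$. The forms $b_j$ are semidefinite, so they vanish on the kernel of $b_E$ and give an additive decomposition of $T$. Hence one of them equals $b_E$. This gives a prime divisor $F\supset Z$ of $X$ with $T_F=T$.

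By Proposition~\ref{prop:disc}(ii), $a_Y(F)\ge w(T)$. Formula \eqref{eq:key} then yields
$$
w(T)=a_Y(E)\ge a_X(E)+a_Y(F)-1\ge a_X(E)+w(T)-1.
$$
Thus $a_X(E)\le1$, so the centre of $E_T$ on $X$ has codimension one.
\end{proof}

\section{Gysin maps and the proof of the main theorem}\label{sec:main}

It remains to show that the divisors $E_T$ contribute independently to cohomology. This follows from Borel's theorem and Deligne's mixed Hodge theory \cite{deligne}. In this section cohomology has complex coefficients, and $F^\bullet$ is the Hodge filtration.

\begin{prop}\label{prop:gysin}
Let $X$ be a smooth model. Let $E_1,\dots,E_m$ be distinct prime divisors on $X$, none of which is a divisor on $A_g$, and let $\widetilde E_i\to E_i$ be resolutions. For $0\le k<g-1$, the Gysin map
$$
\bigoplus_{i=1}^mH^{k,0}(\widetilde E_i)\longrightarrow H^{k+1,1}(X)
$$
is injective.
\end{prop}

\begin{proof}
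A prime divisor on $Y$ has log discrepancy $1$ over $Y$, so by Lemma~\ref{lm:formula} it is also a divisor on $X$. Hence there is a closed subset $C\subset A_g$ of codimension at least two such that $V:=A_g\setminus C$ is an open subset of $X$. By assumption $V$ is disjoint from $E:=\bigcup E_i$.

We first show that $F^{k+1}H^{k+1}(V)=0$, using the exact sequence
$$
H^{k+1}(A_g)\longrightarrow H^{k+1}(V)\longrightarrow H^{k+2}_C(A_g).
$$
Since $0<k+1<g$, Borel's theorem shows that the first group is spanned by polynomials in the $\lambda$-classes, so its $F^{k+1}$ vanishes. The space $A_g$ is rationally smooth. Stratifying $C$, we see that the last group is built from subquotients of groups $H^{k+2-2c}(C')(-c)$, with $C'$ smooth of codimension $c\ge2$. Their $F^{k+1}$ also vanishes. This proves the claim.

On a smooth variety, $F^{k+1}H^{k+1}$ is the space of $(k+1)$-forms with logarithmic poles at infinity, so it restricts injectively to dense open sets. Thus $F^{k+1}H^{k+1}(X\setminus E)=0$. By strictness, the map $H^{k+2}_E(X)\to H^{k+2}(X)$ is injective on $F^{k+1}$.

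The Gysin map factors through $F^{k+1}H^{k+2}_E(X)$. After removing the singular locus of $E$, the map to this group becomes the restriction
$$
\bigoplus_iH^{k,0}(\widetilde E_i)\longrightarrow H^k(E_{\mathrm{reg}}).
$$
This is injective, because a non-zero holomorphic form on a smooth projective variety has non-zero class on every dense Zariski open subset.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:many} with $r=g-1$ and $\varepsilon=1/2$. Since $2\pi e^{3/2}<29$, we have $\#\,\mathcal U_{g-1}\ge(g/29)^{g^2/4}$ for large $g$. Each $T\in\mathcal U_{g-1}$ is additively indecomposable and has $w(T)<18$. So for large $g$, Theorem~\ref{thm:essential} and Lemma~\ref{lm:ET} show that the $E_T$ are distinct prime divisors on $X$. By Proposition~\ref{prop:gysin} with $k=0$, their classes are linearly independent in $H^2(X)$. This gives the bound on $\rho(X)$.

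Since $\Aut(T)=\{\pm1\}$, the divisor $E_T$ dominates the coarse space of $\calX_1^{\times(g-1)}$, and hence that of $\calX_1^{\times10}$. The latter is birational to $\overline M_{1,11}$. Its smooth projective models carry the well-known holomorphic form
$$
\Delta_{12}(\tau)\,d\tau\wedge dz_1\wedge\dots\wedge dz_{10},
$$
where $\Delta_{12}$ is the cusp form of weight $12$. Therefore $h^{11,0}(\widetilde E_T)\ge1$ for each $T$. Proposition~\ref{prop:gysin} with $k=11$ gives the bound on $h^{12,1}(X)$. The bounds on the other Betti numbers follow from the hard Lefschetz theorem.
\end{proof}

\section{The stringy $E$-function}\label{sec:stringy}

We recall the definition from \cite{batyrev}. Let $W\to Y$ be a resolution, and let $\bigcup_jE_j$ be a simple normal crossing divisor containing its exceptional locus. Write $E_J^\circ$ for the set of points lying on $E_j$ exactly for $j\in J$, and $e(\cdot)$ for the Hodge--Deligne polynomial. Then
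\begin{equation}\label{eq:batyrev}
\Est(Y)=\sum_Je(E_J^\circ)\prod_{j\in J}\frac{q-1}{q^{a_Y(E_j)}-1}
\end{equation}
is independent of the choices. The term indexed by $J$ involves only monomials of codegree at least $2\sum_{j\in J}a_Y(E_j)$.

Choose a projective admissible fan $\Sigma$ that refines the perfect cone decomposition and has only basic cones. After a barycentric subdivision, no two rays of the same cone are $\GL(g,\ZZ)$-equivalent. In particular, the stabilizer of a cone fixes it pointwise. Let $Y'\to Y$ be the associated coarse compactification, with strata $\beta(\sigma)$. Let $C\subset Y'$ be the locus where the smooth toroidal stack has automorphisms other than $\pm1$. Then $Y'\setminus C$ is smooth, and its boundary has simple normal crossings.

\begin{lm}\label{lm:fixed}
The locus $C$ has codimension at least $(g-1)/6$ in each stratum. Every divisor $E$ whose centre lies in $C$ satisfies $a_Y(E)\ge(g-1)/6$.
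\end{lm}

\begin{proof}
In a local chart of the stack, $C$ is the union of the fixed loci of the automorphisms $\gamma\ne\pm1$ of the origin. Such a $\gamma$ preserves each branch of the boundary. So there are eigencoordinates $z_1,\dots,z_d$ in which the boundary is $z_1\cdots z_n=0$. On the logarithmic cotangent space, $\gamma$ fixes $dz_i/z_i$ for $i\le n$, and multiplies $dz_i$ for $i>n$ by the eigenvalue of $z_i$.

This cotangent space is the fibre of $\Sym^2\EE$. The automorphism group of the point embeds in the product of $\GL(r,\ZZ)$, where $r$ is the torus rank, and the automorphism group of the abelian part. It therefore acts faithfully on the fibre of $\EE$, and the eigenvalues of $\gamma$ there satisfy the hypotheses of Lemma~\ref{lm:age}. Hence at least $(g-1)/6$ of the coordinates $z_i$ with $i>n$ have non-trivial eigenvalue, and these vanish on the fixed locus. This proves the first claim.

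For the second, Proposition~\ref{prop:disc}(i) allows us to assume that $E$ is unipotent. By \eqref{eq:period}, the polydisc $P$ then maps to a chart of the stack, and $\{s=0\}$ maps into one of the fixed loci. Each coordinate $z_i$ vanishing there pulls back to a multiple of $s$. So $dz_i$ pulls back to $s$ times a logarithmic form. It follows that $\alpha(E)\ge(g-1)/6$.
\end{proof}

For a lattice $T$ of rank at most $g$, let $\sigma_T\in\Sigma$ be the cone that contains it in its relative interior.

\begin{prop}\label{prop:latticesum}
In codegree less than $(g-1)/3$,
$$
\Est(Y)=\sum_{\rank T\le g}q^{-w(T)}\,(q-1)^{\dim\sigma_T}\,e\bigl(\beta(\sigma_T)\bigr).
$$
\end{prop}

\begin{proof}
Take a log resolution $W\to Y'$ that is an isomorphism over $Y'\setminus C$ and in which the preimage of $C$ is a divisor. By Lemma~\ref{lm:fixed}, the terms of \eqref{eq:batyrev} that involve components of this divisor do not contribute in the stated range. By the same lemma, we may replace $\beta(\sigma)\setminus C$ by $\beta(\sigma)$ in the remaining terms. By Lemma~\ref{lm:ET}, the orbit of a cone $\sigma$ with primitive generators $T_1,\dots,T_n$ then contributes
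$$
e(\beta(\sigma))\prod_{j=1}^n\frac{q-1}{q^{w(T_j)}-1}
=(q-1)^n\,e(\beta(\sigma))\sum_{m_1,\dots,m_n\ge1}q^{-\sum m_jw(T_j)}.
$$
The cone $\sigma$ is basic and $w$ is linear on it. So the last sum is the sum of $q^{-w(T)}$ over the integral points $T$ in the relative interior of $\sigma$. Stabilizers of cones act trivially on them, so each lattice occurs exactly once as $\sigma$ runs over the orbits of cones.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stringy}]
Proposition~\ref{prop:many} gives $\kappa\le2\pi e$. If $B<\liminf r/\gamma_r$, then by \eqref{eq:bounds} the lattices with $w(T)\le B$ have bounded rank and bounded determinant, so there are finitely many of them. The numerical bound follows from the Kabatiansky--Levenshtein estimate $\gamma_r\le(1.744+o(1))\,r/(2\pi e)$; see \cite[Ch.~1]{cs}.

By \cite[Theorem~8.1]{ght1}, for any cone $\sigma$ the cohomology of $\beta(\sigma)$ in degrees below $g-\rank\sigma-1$ is algebraic, and equals $R\otimes(\Sym^\bullet V_\sigma)^{G_\sigma}$. Here $V_\sigma$ is the span of $\sigma$, placed in degree two, and $G_\sigma$ is the image in $\GL(V_\sigma)$ of the stabilizer of $\sigma$. In our fan $G_\sigma$ is trivial. Poincar\'e duality on $\beta(\sigma)$ therefore gives
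\begin{equation}\label{eq:stratum}
(q-1)^{\dim\sigma}\,e(\beta(\sigma))=q^d\prod_{i\ge1\text{ odd}}\frac1{1-q^{-i}}
\end{equation}
in codegree less than $g-\rank\sigma-1$.

In Proposition~\ref{prop:latticesum}, only lattices with $w(T)\le B$ contribute in codegree at most $2B$. If $B<\kappa$, there are finitely many of these, so their ranks are bounded. Thus (i) follows from \eqref{eq:stratum}.

Now let $\kappa<B<\kappa+1$. The lattices with $w(T)\le B-1$ are finite in number. By \eqref{eq:stratum}, their contribution to the sum in (ii) is independent of $g$ for large $g$. For any $\sigma$, the left side of \eqref{eq:stratum} is a polynomial in $u,v$ with leading term $q^d$, since $\beta(\sigma)$ is irreducible. So each lattice with $B-1<w(T)\le B$ and rank at most $g$ contributes exactly $1$. Since $B>\kappa$, the number of these lattices tends to infinity with $g$. This proves (ii).
\end{proof}

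\section{Examples, and rationally smooth compactifications}\label{sec:examples}

Theorem~\ref{thm:essential} is effective, and already applies in moderate genus. By \eqref{eq:bounds}, the lattice $E_8$ has dyadic trace at most $4$, and the Leech lattice at most $6$. Their divisors therefore lie on every smooth model of $A_g$ for $g\ge26$ and $g\ge38$, respectively.

King \cite{king} showed that there are more than $10^7$ even unimodular lattices of rank $32$ without roots. They are orthogonally indecomposable, since all even unimodular lattices of rank $8$ or $16$ have roots. Their dyadic trace is at most $8$. By Theorem~\ref{thm:essential} and Proposition~\ref{prop:gysin}, \emph{for $g\ge50$ every smooth model of $A_g$ has Picard number greater than $10^7$}.

\medskip
The Hopf algebra structure in \cite{ght2} needs only rational smoothness, that is, simplicial cones. Theorem~\ref{thm:main} does not cover models with quotient singularities. For toroidal ones, a separate and simpler argument rules out stability.

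\begin{prop}\label{prop:simplicial}
The toroidal compactification of $A_g$ given by any complete simplicial admissible fan has second Betti number at least $\lfloor\log_2g\rfloor-3$.
\end{prop}

\begin{proof}
Let $T$ be the Barnes--Wall lattice of rank $r=2^m\le g$, with $m\ge4$. Its automorphism group $H$ is an extension of $\Omega^+(2m,2)$ by an extraspecial $2$-group $H_0$, which acts absolutely irreducibly \cite{nrs}. So the only $H_0$-invariant forms in $\Sym^2\RR^r$ are the multiples of $T$. The invariant complement of $\RR T$ has a basis of $H_0$-eigenvectors with distinct characters, indexed by the non-zero singular vectors in $\mathbb F_2^{2m}$. The group $H$ permutes these characters transitively, so the complement is an irreducible $H$-module.

Let $\sigma$ be the cone containing $T$ in its relative interior. It lies in $\Sym^2\RR^r$ and is preserved by $H$. Hence $\dim\sigma$ is either $1$ or $2^{m-1}(2^m+1)$. The generators of $\sigma$ are linearly independent, and the sum of each $H_0$-orbit of generators is a multiple of $T$. So they form a single $H_0$-orbit, and $\dim\sigma$ is a power of two. Thus $\dim\sigma=1$.

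We obtain a boundary divisor for each $m$. The classes of these divisors are linearly independent, because the compactification is rationally smooth and $H^1(A_g,\QQ)=0$.
\end{proof}

\begin{rem}
The results of \cite{cpt}, which rely on Arthur's classification, imply that smooth toroidal stacks have no odd cohomology in degree less than $13$. We do not know whether $A_g$ has a smooth projective model with this property, and so whether the degree $13$ in Theorem~\ref{thm:main} is optimal.
\end{rem}

\begin{thebibliography}{GHT18b}

\bibitem[AMRT10]{amrt} A.~Ash, D.~Mumford, M.~Rapoport and Y.-S.~Tai, \emph{Smooth compactifications of locally symmetric varieties}, 2nd ed., Cambridge Univ. Press, 2010.

\bibitem[BB66]{bb} W.~Baily and A.~Borel, Compactification of arithmetic quotients of bounded symmetric domains, \emph{Ann. of Math.} 84 (1966), 442--528.

\bibitem[Ban90]{bannai} E.~Bannai, Positive definite unimodular lattices with trivial automorphism groups, \emph{Mem. Amer. Math. Soc.} 85 (1990), no.~429.

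\bibitem[BC75]{bc} E.~S.~Barnes and M.~J.~Cohn, On the inner product of positive quadratic forms, \emph{J. London Math. Soc.} (2) 12 (1975), 32--36.

\bibitem[Bat99]{batyrev} V.~Batyrev, Non-Archimedean integrals and stringy Euler numbers of log-terminal pairs, \emph{J. Eur. Math. Soc.} 1 (1999), 5--33.

\bibitem[Bor74]{borel} A.~Borel, Stable real cohomology of arithmetic groups, \emph{Ann. Sci. \'Ecole Norm. Sup.} 7 (1974), 235--272; Part II in \emph{Manifolds and Lie groups}, Progr. Math. 14, Birkh\"auser, 1981, 21--55.

\bibitem[BGS95]{bgs} C.~Bouvier and G.~Gonzalez-Sprinberg, Syst\`eme g\'en\'erateur minimal, diviseurs essentiels et $G$-d\'esingularisations de vari\'et\'es toriques, \emph{Tohoku Math. J.} 47 (1995), 125--149.

\bibitem[CPT26]{cpt} S.~Canning, D.~Petersen and O.~Ta\"ibi, The low degree cohomology of compactifications of $A_g$, arXiv:2601.05888.

\bibitem[CL83]{chle} R.~Charney and R.~Lee, Cohomology of the Satake compactification, \emph{Topology} 22 (1983), 389--423.

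\bibitem[CS99]{cs} J.~H.~Conway and N.~J.~A.~Sloane, \emph{Sphere packings, lattices and groups}, 3rd ed., Springer, 1999.

\bibitem[Del71]{deligne} P.~Deligne, Th\'eorie de Hodge II, III, \emph{Publ. Math. IH\'ES} 40 (1971), 5--57, and 44 (1974), 5--77.

\bibitem[EK39]{ek} P.~Erd\H os and C.~Ko, On definite quadratic forms which are not the sum of two definite or semi-definite forms, \emph{Acta Arith.} 3 (1939), 102--122.

\bibitem[FC90]{fc} G.~Faltings and C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[FP12]{fp} J.~Fern\'andez de Bobadilla and M.~Pe Pereira, The Nash problem for surfaces, \emph{Ann. of Math.} 176 (2012), 2003--2029.

\bibitem[GHT13]{ght1} S.~Grushevsky, K.~Hulek and O.~Tommasi, Stable cohomology of the perfect cone toroidal compactification of $\mathcal A_g$, arXiv:1307.4646.

\bibitem[GHT17]{ght2} S.~Grushevsky, K.~Hulek and O.~Tommasi, Stable Betti numbers of (partial) toroidal compactifications of the moduli space of abelian varieties, with an appendix by M.~Dutour Sikiri\'c, arXiv:1702.06218.

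\bibitem[IK03]{ik} S.~Ishii and J.~Koll\'ar, The Nash problem on arc families of singularities, \emph{Duke Math. J.} 120 (2003), 601--620.

\bibitem[Kin03]{king} O.~King, A mass formula for unimodular lattices with no roots, \emph{Math. Comp.} 72 (2003), 839--863.

\bibitem[KM98]{km} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[MH73]{mh} J.~Milnor and D.~Husemoller, \emph{Symmetric bilinear forms}, Springer, 1973.

\bibitem[NRS01]{nrs} G.~Nebe, E.~Rains and N.~J.~A.~Sloane, The invariants of the Clifford groups, \emph{Des. Codes Cryptogr.} 24 (2001), 99--121.

\bibitem[PY00]{py} C.~Poor and D.~Yuen, Linear dependence among Siegel modular forms, \emph{Math. Ann.} 318 (2000), 205--234.

\bibitem[SB06]{sb} N.~I.~Shepherd-Barron, Perfect forms and the moduli space of abelian varieties, \emph{Invent. Math.} 163 (2006), 25--45.

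\bibitem[Tai82]{tai} Y.-S.~Tai, On the Kodaira dimension of the moduli space of abelian varieties, \emph{Invent. Math.} 68 (1982), 425--439.

\end{thebibliography}

\end{document}
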